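\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}

\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\ms}[1]{\mathscr #1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\operatorname{H}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\rk}{rk}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}

\title[The cone conjecture beyond K3 surfaces]{A note on the cone conjecture in positive characteristic beyond K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

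\begin{document}
\begin{abstract}
We prove that a smooth projective variety of any dimension in characteristic $p>0$ with semiample (for instance, trivial) anticanonical bundle has only finitely many very ample classes of each degree, up to automorphisms. We also prove the cone conjecture for two classes of surfaces that need not be klt or even log canonical: normal projective Gorenstein surfaces in characteristic $p>0$ with numerically trivial canonical class, and normal projective surfaces over $\overline{\F}_p$ with pseudo-effective anticanonical class. The last statement fails over every algebraically closed field that is not algebraic over a finite field.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

Sterk \cite{sterk} proved the cone conjecture for complex K3 surfaces, and Lieblich and Maulik \cite[Theorem 6.1]{LM} carried his results to characteristic $p>2$. Their theorem says that $\Aut(X)$ agrees, up to finite groups, with the group of isometries of $\Pic(X)$ preserving the nef cone. It also says that $\Aut(X)$ is finitely generated, has a rational polyhedral fundamental domain on the nef cone, and has finitely many orbits of nodal classes. The last three assertions follow from the first by lattice theory. The first comes from a Torelli theorem, either over the complex numbers or in Ogus's crystalline form.

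In this note we extend the theorem in two directions, for every prime $p$. The first concerns the dimension. If $X$ is a smooth projective variety with $-K_X$ semiample, we show that the ample, globally generated classes of bounded degree form finitely many orbits under $\Aut(X)$ (Theorem \ref{T:finite}). This applies to every smooth Calabi--Yau variety, whether or not it lifts to characteristic $0$, and gives a version of the first assertion above in all dimensions.

The second direction concerns singularities (Theorem \ref{T:main}). We prove the analogues of all four assertions for every normal projective Gorenstein surface with $K_X\equiv0$, for example for every normal quartic. Over $\overline{\F}_p$ we prove them for every normal projective surface with $-K_X$ pseudo-effective. Thus over $\overline{\F}_p$ the cone conjecture for Calabi--Yau surface pairs needs no hypothesis on the singularities of the pair.

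The main tool is a height estimate, which takes the place of the Torelli theorem. Spread $X$ out over a curve. Using the trace of Frobenius, we show that the sections of a power of a polarization form a vector bundle on the curve that is nearly semistable, with an error that depends only on the model and the degree. All polarizations of $X$ of a given degree therefore have moduli points of bounded height, and over a finitely generated field of characteristic $p$ there are finitely many such points.

Over the complex numbers, Totaro \cite{totaro} proved the cone conjecture for klt surface pairs and pointed out that it fails for log canonical ones. Versions beyond that range are due to J.~Li \cite{li} and Lazi\'c--Stenger--Xie \cite{LSX}. In positive characteristic the known cases include K3 surfaces over nonclosed fields with $p>2$ \cite{BLvL}, abelian varieties \cite{PS}, and Enriques surfaces \cite{wang,BMS}. Finiteness of polarizations of a given degree is a theorem of Narasimhan and Nori \cite{NN} for abelian varieties; for work on this question in characteristic $0$ see \cite{huybrechts,serebrennikov}.

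Several of our ideas have precedents. The use of heights over function fields to produce endomorphisms goes back to Zarhin \cite{zarhin}. The combination of Frobenius with Castelnuovo--Mumford regularity is due to Keeler \cite{keeler} and Schwede \cite{schwede}. Proposition \ref{P:gap} is in the spirit of the bounds on nef thresholds in \cite{CP}.

Section \ref{S:heights} contains the height estimate, and section \ref{S:finite} deduces the finiteness theorem. In section \ref{S:cones} we pass from polarizations to fundamental domains. Section \ref{S:anti} treats rational surfaces with an anticanonical curve, and section \ref{S:main} assembles the result for surfaces. Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $N^1(X)$ is the group of Cartier divisors modulo numerical equivalence.

\section{Some estimates for sections over a curve}\label{S:heights}

We will use the following standard fact \cite[Corollaire 6.11]{kleiman}. Geometrically integral projective varieties of dimension $n$ and degree at most $d$ span linear spaces of dimension less than $n+d$, have finitely many Hilbert polynomials, and have regularity at most some $R(n,d)$. For $j\geq R(n,d)$, such a variety is cut out by forms of degree $j$, and the forms of degree $j$ surject onto the sections of $\ms O(j)$.

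In this section $C$ is a smooth projective curve of genus $g$ over an algebraically closed field of characteristic $p$, with function field $F$. We fix a smooth, projective, geometrically connected $F$-variety $X$ of dimension $n\geq1$, an integer $r\geq1$ such that $\omega_X^{-r}$ is globally generated, and an integer $d\geq1$.

\begin{prop}\label{P:height}
There are an integer $m_0>0$ depending only on $(n,r,d)$, and a constant $c$ depending only on $(X,r,d)$, with the following property. For every very ample invertible sheaf $L$ on $X$ of degree at most $d$, there is a basis of $\HH^0(X,L^{m_0})$ such that, for all $j\geq1$, the $\ms O_C$-submodule $\ms E_j$ of the constant sheaf $\HH^0(X,L^{jm_0})$ generated by the monomials of degree $j$ in this basis satisfies
$$\deg\ms E_j\leq(jc+g)\rk\ms E_j.$$
\end{prop}

We first make some choices that do not involve $L$. Let $\mathcal X\to C$ be a normal projective model of $X$, and let $U\subset\mathcal X$ be its regular locus. Then $U$ contains $X$, and its complement has codimension at least $2$. Write $\omega$ for the canonical sheaf of $U$ and for its restriction to $X$, which is isomorphic to $\omega_X$. Fix a closed point $o\in C$ with fiber $\Phi\subset U$.

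For an invertible sheaf $\ms M$ on $U$ and $a\in\R$, let
$$V(\ms M,a)\subset\HH^0(X,\ms M|_X)$$
be the $F$-span of $\HH^0(U,\ms M(-\lceil a\rceil\Phi))$. These spaces decrease with $a$, and they satisfy
$$V(\ms M,a)\cdot V(\ms M',a')\subset V(\ms M\otimes\ms M',a+a').$$
Since $C\setminus\{o\}$ is affine, $V(\ms M,a)$ is all of $\HH^0(X,\ms M|_X)$ for $a\ll0$. Choose $\delta\geq0$ with
$$V(\omega^{-r},-r\delta)=\HH^0(X,\omega^{-r}).$$
Finally, choose $z\in F\setminus F^p$ that is regular away from $o$, and let $\gamma-1$ be the order of its pole at $o$.

Now let $L$ be very ample of degree at most $d$, and extend it in any way to an invertible sheaf $\ms L$ on $U$. Call a space of sections on $X$ \emph{free} if it has no base points. With $j$ running over the positive integers, set
$$\tau=\sup\{a/j: V(\ms L^j,a)\neq0\},\qquad
\theta=\sup\{a/j: V(\ms L^j,a)\text{ is free}\}.$$
Then $-\infty<\theta\leq\tau<\infty$. The last inequality follows by taking degrees of effective Weil divisors with respect to an ample class on $\mathcal X$. Our aim is to bound $\tau-\theta$ independently of $L$.

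\begin{lem}\label{L:all}
Let $t<\theta$, and let $\ms M$ be an invertible sheaf on $U$. For $j\gg0$ we have $V(\ms M\otimes\ms L^j,jt)=\HH^0(X,\ms M|_X\otimes L^j)$.
\end{lem}
\begin{proof}
Choose a free space $V_0=V(\ms L^{j_0},a_0)$ with $a_0/j_0>t$. It defines a finite morphism, so $\bigoplus_{j\geq0}\HH^0(X,\ms M|_X\otimes L^j)$ is a finite module over $\Sym V_0$. Each of its finitely many generators lies in some step of the filtration. The part of degree $j$ therefore lies in a step with index $ja_0/j_0-O(1)$.
\end{proof}

Let $q$ be a power of $p$, and let $\Fr$ be the absolute $q$-power Frobenius. The trace map $\Fr_*\omega\to\omega$ on $U$ generates $\ms Hom(\Fr_*\omega,\omega)$ as an $\Fr_*\ms O_U$-module \cite[\S1.3]{BK}. Twisting it by $\ms L^m$ and restricting to $X$ gives an additive map
$$T_q:\HH^0(X,\omega\otimes L^{qm})\to\HH^0(X,\omega\otimes L^m).$$
It satisfies $T_q(v^qu)=vT_q(u)$ whenever $v$ is an element of $F$ or a section of $L$.

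\begin{lem}\label{L:trace}
We have $T_q\big(V(\omega\otimes\ms L^{qm},a)\big)\subset V(\omega\otimes\ms L^m,\,a/q-\gamma)$.
\end{lem}
\begin{proof}
The elements $1,z,\ldots,z^{q-1}$ form a basis of $F$ over $F^q$. So the left side is spanned over $F$ by the elements $T_q(z^iu)$ with $0\leq i<q$ and $u\in\HH^0(U,\omega\otimes\ms L^{qm}(-\lceil a\rceil\Phi))$. Put $b=\lfloor a/q\rfloor-(\gamma-1)$. Then $z^iu$ is a section of $\omega\otimes\ms L^{qm}(-qb\Phi)$ on $U$, so its trace is a section of $\omega\otimes\ms L^m(-b\Phi)$ on $U$. Finally, $b\geq a/q-\gamma$.
\end{proof}

\begin{lem}\label{L:free}
Let $m=n+1$ and let $q$ be sufficiently large. If $0\leq j\leq q/(2d)$ and $s\in\HH^0(X,L^j)$ is nonzero, then $T_q\big(s\cdot\HH^0(X,\omega\otimes L^{qm-j})\big)$ is free.
\end{lem}
\begin{proof}
This space is the image on global sections of the map of coherent sheaves
$$\ms F:=\Fr_*(\omega\otimes L^{qm-j})\to\omega\otimes L^m$$
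given by multiplication by $s$ followed by the trace. For $1\leq i\leq n$ we have
$$\HH^i(X,\ms F\otimes L^{-i})=\HH^i(X,\omega\otimes L^{q(m-i)-j}).$$
The exponent is at least $q/2$, so this group vanishes for large $q$ by Serre's theorem. Thus $\ms F$ is $0$-regular with respect to $L$, and hence globally generated.

It remains to see that the map of sheaves is surjective at each closed point $x\in X$. As $L$ is very ample, the divisor of $s$ has multiplicity at most $jd<q$ at every geometric point. After trivializing $L$ and $\omega$ near $x$, we therefore have $s\notin\mathfrak m_x^q$, and in particular $s\notin\mathfrak m_x\cdot\Fr_*\ms O_{X,x}$. The module $\Fr_*\ms O_{X,x}$ is finite and free, so some linear form on it takes $s$ to $1$. Every linear form is multiplication by an element followed by the trace, which gives the surjectivity.
\end{proof}

\begin{prop}\label{P:gap}
We have $\tau-\theta\leq2d(\gamma+\delta)$.
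\end{prop}
\begin{proof}
Let $m=n+1$, $t<\theta$ and $t'<\tau$. Choose $j_0\geq1$ and a nonzero element $s_0\in V(\ms L^{j_0},j_0t')$. For large $q$, let $j$ be the largest multiple of $j_0$ not exceeding $q/(2d)$, and put $s=s_0^{j/j_0}$. By Lemma \ref{L:all},
$$s\cdot\HH^0(X,\omega\otimes L^{qm-j})\subset V\big(\omega\otimes\ms L^{qm},\ jt'+(qm-j)t\big).$$
Lemmas \ref{L:trace} and \ref{L:free} now show that $V(\omega\otimes\ms L^m,b)$ is free, where
$$b=mt+\frac jq(t'-t)-\gamma.$$
Taking $r$-fold products and multiplying by the sections of $\omega^{-r}$, we find that $V(\ms L^{rm},r(b-\delta))$ is free. By the definition of $\theta$, this gives $m\theta\geq b-\delta$. Let $q\to\infty$, and then $t\to\theta$ and $t'\to\tau$. We obtain
$$m\theta\geq m\theta+\frac{\tau-\theta}{2d}-\gamma-\delta,$$
as desired.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:height}]
This time let $m=n+2$. For large $q$, put $W=T_q\big(\HH^0(X,\omega\otimes L^{qm})\big)$. This space contains the product of $\HH^0(X,L)$ with the free space given by Lemma \ref{L:free} for $s=1$, so it defines a closed immersion. By Lemmas \ref{L:all} and \ref{L:trace} it lies in $V(\omega\otimes\ms L^m,m(\theta-1)-\gamma)$. It follows that
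$$V\big(\ms L^{rm},\ rm(\theta-1)-r(\gamma+\delta)\big)\supset W^r\cdot\HH^0(X,\omega^{-r})$$
also defines a closed immersion, of degree at most $(rm)^nd$.

Put $R=R(n,(rm)^nd)$ and $m_0=Rrm$. The $R$-fold products of elements of this space span $\HH^0(X,L^{m_0})$. Together with Proposition \ref{P:gap}, this gives
$$\HH^0(X,L^{m_0})=V(\ms L^{m_0},m_0\tau-c),\qquad c=m_0\big(2d(\gamma+\delta)+1\big)+Rr(\gamma+\delta).$$

Let $a=\lceil m_0\tau-c\rceil$, and choose the basis inside $\HH^0(U,\ms L^{m_0}(-a\Phi))$. Then $\ms E_j$ is contained in the direct image of $\ms L^{jm_0}(-ja\Phi)$. For $l=\lfloor jc\rfloor+1$ we have $ja+l>jm_0\tau$, so $\ms E_j(-l\cdot o)$ has no nonzero section. Riemann--Roch on $C$ gives $\deg\ms E_j\leq(l-1+g)\rk\ms E_j$.
\end{proof}

\section{Counting polarizations in any dimension}\label{S:finite}

\begin{thm}\label{T:finite}
Let $X$ be a smooth projective variety over $k$ with $-K_X$ semiample. For every $d$, the classes in $N^1(X)$ of ample, globally generated invertible sheaves of degree at most $d$ form finitely many orbits under $\Aut(X)$.
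\end{thm}

We deduce this from the following statement, which we will also use for surfaces.

\begin{prop}\label{P:finite}
Let $X$ be a smooth projective variety over $k$, and let $\Lambda\subset\Pic(X)$ be a finitely generated subgroup. Suppose that $-K_X$ is semiample or that $k=\overline{\F}_p$. Then the classes of the very ample $L\in\Lambda$ of degree at most $d$ lie in finitely many $\Aut(X)$-orbits in $N^1(X)$.
\end{prop}

We need a form of Northcott's theorem. Let $\kappa\subset k$ be a finitely generated field with transcendence basis $t_1,\ldots,t_l$ over $\F_p$. Put $\kappa_i=\F_p(t_j:j\neq i)$, and let $k_i$ be its algebraic closure in $k$. The compositum $F_i=k_i\kappa$ is the function field of a smooth projective curve $C_i$ over $k_i$.

\begin{lem}\label{L:northcott}
For every $B$, only finitely many elements of $\kappa$ have degree at most $B$ as rational functions on each of $C_1,\ldots,C_l$.
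\end{lem}
\begin{proof}
For each $i$, fix a finite extension $\kappa_i'$ of $\kappa_i$ such that $\kappa\kappa_i'$ and $k_i$ are linearly disjoint over $\kappa_i'$. Let $a$ be an element as in the statement, and let $P\in\F_p[T,t_1,\ldots,t_l]$ be irreducible with $P(a,t_1,\ldots,t_l)=0$. Its degree in $T$ is at most $[\kappa:\F_p(t_1,\ldots,t_l)]$. If $P$ involves $t_i$, then $a$ is transcendental over $\kappa_i$, and
$$\deg_{t_i}P=[\kappa_i(a,t_i):\kappa_i(a)]\leq[\kappa\kappa_i':\kappa_i(a)]=[F_i:k_i(a)]\,[\kappa_i':\kappa_i]\leq B\,[\kappa_i':\kappa_i].$$
So $P$ belongs to a finite set of polynomials.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:finite}]
If $k=\overline{\F}_p$, then $X$ and generators of $\Lambda$ are defined over one finite field. Each $L$ embeds $X$ as a subvariety defined over that field, and the degrees of these subvarieties and the dimensions of the ambient spaces are bounded. There are finitely many such subvarieties, and two sheaves with the same image differ by an automorphism of $X$.

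Now suppose that $\omega_X^{-r}$ is globally generated. Let $n=\dim X$, let $m_0$ be as in Proposition \ref{P:height}, and let $j=R(n,m_0^nd)$. Dividing the sheaves $L$ into finitely many sets, we may assume that $N=h^0(L^{m_0})$ and $h^0(L^{jm_0})$ are constant. A basis of $\HH^0(X,L^{m_0})$ gives a quotient
$$\Sym^j(k^N)\to\HH^0(X,L^{jm_0}),$$
that is, a point of a Grassmannian $G$. Its $\GL_N(k)$-orbit depends only on $L$ and determines the pair $(X,L^{m_0})$ up to isomorphism. Since $N^1(X)$ is torsion free, it is enough to show that finitely many orbits occur.

By Rosenlicht's theorem \cite{rosenlicht}, a variety with an action of an algebraic group has a dense invariant open subset with a geometric quotient. We apply this over $\overline{\F}_p$ and use Noetherian induction. We obtain a partition of $G$ into finitely many invariant locally closed subvarieties $Z$, each with a morphism $\psi$ to an affine space whose nonempty geometric fibers are single orbits. We may assume that all of our orbits lie in one $Z$. Write $\psi(L)$ for the value of $\psi$ on the orbit attached to $L$.

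Choose a finitely generated field $\kappa\subset k$ over which $X$, generators of $\Lambda$, $Z$ and $\psi$ are defined. Using a basis defined over $\kappa$, we see that $\psi(L)$ has coordinates in $\kappa$.

Fix $i$, and apply Proposition \ref{P:height} to $X_{F_i}$. The basis it provides gives an $F_i$-point of $Z$. The corresponding morphism $C_i\to G$ pulls the universal quotient back to $\ms E_j$, so its Pl\"ucker degree is bounded independently of $L$. On each member of a fixed finite open cover of $Z$, the coordinates of $\psi$ are ratios of fixed forms in the Pl\"ucker coordinates. Hence the coordinates of $\psi(L)$ have bounded degree on $C_i$. This holds for every $i$, so Lemma \ref{L:northcott} leaves finitely many possibilities for $\psi(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:finite}]
Choose $\Lambda$ mapping onto $N^1(X)$. Let $L$ be ample and globally generated, and let $L'\in\Lambda$ be numerically equivalent to it. By \cite[Theorem 1.1]{keeler}, $\omega_X\otimes L^{n+1}\otimes A$ is very ample for every ample $A$. Since $-K_X$ is nef, we may take $A=(L')^{n+2}\otimes L^{-n-1}\otimes\omega_X^{-1}$. Thus $(L')^{n+2}$ is very ample, and Proposition \ref{P:finite} applies to it.
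\end{proof}

\begin{cor}\label{C:index}
Let $X$ be as in Theorem \ref{T:finite}. The image of $\Aut(X)$ has finite index in the group of automorphisms of $N^1(X)$ that preserve the top intersection form and the set of ample, globally generated classes.
\end{cor}
\begin{proof}
Let $H$ be very ample. Its orbit under the larger group is a finite union of $\Aut(X)$-orbits. Its stabilizer preserves a lattice and the compact neighborhood $\{x:H\pm x\text{ nef}\}$ of the origin, so it is finite.
\end{proof}

\section{Passing from polarizations to nef cones}\label{S:cones}

Let $X$ be a normal projective variety over $k$. As in \cite{LM}, we work with $\Nef(X)_+$, the convex hull of the rational nef classes. We say that $X$ has the \emph{cone property} if the image of $\Aut(X)$ in $\GL(N^1(X))$ has a rational polyhedral fundamental domain on $\Nef(X)_+$. Looijenga proved that this holds as soon as the translates of a rational polyhedral subcone of $\Nef(X)_+$ cover the ample cone, and that the image is then finitely presented \cite[4.1, 4.14, 4.15]{looijenga}.

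For an ample class $H\in N^1(X)$, let $\Pi(H)$ be the cone spanned by the finitely many $x\in N^1(X)$ for which $x$ and $H-x$ are nef. Theorem \ref{T:finite} turns the cone property into a statement that does not mention automorphisms.

\begin{cor}\label{C:criterion}
Let $X$ be smooth with $-K_X$ semiample. Then $X$ has the cone property if and only if the ample cone is covered by cones $\Pi(H)$ with $H$ ample, globally generated and of bounded degree. In particular, $X$ has the cone property if it admits a finite surjective morphism to a normal projective variety that has the cone property and the same Picard number.
\end{cor}
\begin{proof}
The cones in such a covering lie in finitely many orbits, and Looijenga's criterion applies to the sum of a set of representatives. Conversely, a rational polyhedral fundamental domain lies in $\Pi(H)$ for a sufficiently ample $H$, and the translates of $H$ give a covering. Such a covering pulls back along a finite morphism as in the statement.
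\end{proof}

On a surface, the covering comes from reduction theory. We will often use the following form of the Hodge index theorem. If $H^2>0$, then
\begin{equation}\label{E:hodge}
\|x\|_H^2=2(x\cdot H)^2/H^2-x^2
\end{equation}
is positive definite, and $|x\cdot y|\leq\|x\|_H\|y\|_H$.

\begin{lem}\label{L:bounded}
Let $Y$ be a smooth projective surface with $-K_Y$ pseudo-effective.
\begin{enumerate}
\item The self-intersections of integral curves on $Y$ are bounded below.
\item Every ample $H$ satisfies $0\leq-K_Y\cdot H\leq3H^2$.
\item For every $d$ there is an $m$ such that $L^m$ is very ample for all ample invertible sheaves $L$ of degree at most $d$.
\end{enumerate}
\end{lem}
\begin{proof}
A curve $B$ outside the negative part of the Zariski decomposition of $-K_Y$ has $K_Y\cdot B\leq0$, so $B^2\geq-2$ by adjunction. For (2), Mori's cone theorem \cite{mori} shows that $K_Y+3H$ is nef. By (2), finitely many Hilbert polynomials occur in (3). Smooth polarized surfaces with a given Hilbert polynomial form a bounded family in every characteristic \cite{MM,kollar}, which proves (3).
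\end{proof}

\begin{prop}\label{P:cells}
Let $X$ be a normal projective surface with a resolution on which the self-intersections of integral curves are bounded below.
\begin{enumerate}
\item The ample cone is covered by cones $\Pi(H)$ with $H$ ample and $H^2$ bounded.
\item For every $d$ there is a $d'$ such that each nef $L\in N^1(X)$ with $0<L^2\leq d$ admits an ample $H\in N^1(X)$ with $H^2\leq d'$ and $H\cdot L\leq d'$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $N=N^1(X)$. Let $\ms C$ be its positive cone, and let $O^+$ be the group of isometries of $N$ preserving $\ms C$. An integral curve on $X$ defines a vector in the dual lattice $N^\vee\subset N\otimes\Q$. This vector is the orthogonal projection of the strict transform along a negative definite subspace, so its square is at least $-b$ for a fixed $b$. Put
$$\ms W=\{w\in N^\vee:-b\leq w^2<0\}.$$
This set is $O^+$-invariant, and the nef cone is cut out of $\overline{\ms C}$ by some of the inequalities $x\cdot w\geq0$ with $w\in\ms W$.

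By reduction theory \cite[Chapter II]{AMRT}, there is a rational polyhedral cone $P\subset\overline{\ms C}$ whose $O^+$-translates form a locally finite cover of $\ms C$. We claim that only finitely many $w\in\ms W$ take both signs on $P$ (compare \cite{MY}). For such a $w$ there are primitive generators $x,y$ of extremal rays of $P$ such that $u=w\cdot x$ and $v=-w\cdot y$ are positive integers. The projection $w'$ of $w$ to their span satisfies
$$-b\leq w^2\leq(w')^2=-\frac{y^2u^2+2(x\cdot y)uv+x^2v^2}{(x\cdot y)^2-x^2y^2}.$$
This bounds $u$ and $v$, and hence $w'$. It then bounds $w-w'$, which lies in a negative definite space. The claim follows.

The hyperplanes $w^\perp$ therefore cut $P$ into finitely many rational polyhedral cones of full dimension. Call their $O^+$-translates \emph{cells}. The \emph{center} of a cell is the sum of the primitive generators of its extremal rays. The centers have bounded square. A cell that contains an ample class consists of nef classes; its center $H$ is then ample, and the cell lies in $\Pi(H)$. This proves (1).

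By local finiteness, a class $L$ as in (2) lies in finitely many cells, and one of them contains an ample class. The vectors with $0<L^2\leq d$ form finitely many $O^+$-orbits, so the product of $L$ with the center of that cell is bounded.
\end{proof}

We say that a normal projective surface $X$ has \emph{property} (F) if, for every $d$, the ample classes in $N^1(X)$ of square at most $d$ form finitely many $\Aut(X)$-orbits.

\begin{cor}\label{C:F}
Let $\pi:Y\to X$ be a resolution of a normal projective surface, with $-K_Y$ pseudo-effective.
\begin{enumerate}
\item If $X$ has property \textup{(F)}, then it has the cone property.
\item If $Y$ has property \textup{(F)}, then so does $X$.
\item If $-K_Y$ is semiample or $k=\overline{\F}_p$, then $Y$ has property \textup{(F)}.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) follows from Proposition \ref{P:cells}(1) and Looijenga's criterion.

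For (2), let $L$ be ample on $X$ with $L^2\leq d$, and apply Proposition \ref{P:cells}(2) to $\pi^*L$. After an automorphism of $Y$, the class $H$ lies in a fixed finite set. By \eqref{E:hodge}, so does $\pi^*L$. An automorphism of $Y$ taking $\pi^*L$ to $\pi^*L'$, with $L$ and $L'$ ample, permutes the exceptional curves of $\pi$ and hence descends to $X$.

Part (3) follows from Lemma \ref{L:bounded}(3) and Proposition \ref{P:finite}, applied to a group $\Lambda$ that maps onto $N^1(Y)$.
\end{proof}

\section{Rational surfaces with an anticanonical curve}\label{S:anti}

Let $Y$ be a smooth projective rational surface, and let $D\in|-K_Y|$. We allow $D$ to be reducible and nonreduced. A \emph{blowdown structure} on $Y$ is a sequence of point blowups
$$Y=Y_s\to\cdots\to Y_0=\Sigma_e,$$
ending with a Hirzebruch surface. Its \emph{basis} is the ordered basis of $\Pic(Y)$ formed by the pullbacks of the fiber class $f$, the class $\sigma$ of a section of square $-e$, and the exceptional curves. The next lemma is a version of the Torelli theorems for anticanonical pairs in \cite{looijenga-anti,harbourne,GHK}. We include a proof that allows arbitrary $D$.

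\begin{lem}\label{L:torelli}
Suppose that two blowdown structures on $Y$ have the same $e$, and that corresponding members of their bases have isomorphic restrictions to $D$. Then an automorphism of $Y$ carries one basis to the other.
\end{lem}
\begin{proof}
We use primes for the second structure. Let $D_i\in|-K_{Y_i}|$ be the pushforward of $D$. For a single blowup $\beta:Y_i\to Y_{i-1}$ we have $R\beta_*\omega_{Y_i}=\omega_{Y_{i-1}}$, and so $\beta_*\ms O_{D_i}=\ms O_{D_{i-1}}$. Consequently
$$D_i=\Proj\bigoplus_m\HH^0(D,A^m|_D)$$
for every ample $A$ on $Y_i$, and $\Pic(D_i)\to\Pic(D)$ is injective. There are ample classes on $Y_i$ and $Y_i'$ with the same coordinates in the two bases. We thus obtain isomorphisms $\alpha_i:D_i\to D_i'$ that commute with the maps from $D$ and match the restrictions of the bases. We show by induction that $\alpha_i$ extends to an isomorphism $Y_i\to Y_i'$ matching the bases.

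For $i=0$, put $M=\sigma+(e+1)f$. For $A=f$, $M-f$ and $M$, the sheaf $\omega_{Y_0}(A)$ has vanishing $\HH^0$ and $\HH^1$, so $\HH^0(Y_0,A)=\HH^0(D_0,A)$. The system $|M|$ embeds $Y_0$ as a scroll. This scroll is cut out by the $2\times2$ minors of the matrix of the multiplication map
$$\HH^0(f)\otimes\HH^0(M-f)\to\HH^0(M),$$
and the same matrix determines its ruling. All of this can be read off on $D_0$, so $\alpha_0$ extends.

For the inductive step, identify $Y_{i-1}$ with $Y'_{i-1}$ so that $\alpha_{i-1}$ is the identity. Let $x$ be the center of $\beta$, with ideal sheaf $\ms I_x$ and exceptional curve $E$. The sheaf $\omega_{Y_i}(E)$ has vanishing $\HH^0$ and $\HH^1$, so $\HH^0(D_i,\ms O(E))$ is spanned by the restriction $\eps$ of the canonical section. Since $\omega_{Y_i}(-E)=\beta^*\omega_{Y_{i-1}}$, we have
$$\beta_*\ms O_{D_i}(-E)=\ms I_x/\ms O(-D_{i-1}).$$
Thus multiplication by $\eps$ identifies $\beta_*\ms O_{D_i}(-E)$ with the ideal of $x$ in $D_{i-1}$.

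It follows that the morphism $D_i\to D_{i-1}$ and the sheaf $\ms O_{D_i}(E)$ determine $x$. Up to a scalar, they also determine the map $\ms I_x\to\beta_*\ms O_{D_i}(-E)$, whose adjoint defines the embedding of $D_i$ in $Y_i=\Proj\Sym\ms I_x$. Hence $x=x'$, and the resulting identification of $Y_i$ with $Y_i'$ restricts to $\alpha_i$.
\end{proof}

Write $\Lambda_D\subset\Pic(Y)$ for the group of classes of degree $0$ on every component of $D$.

\begin{prop}\label{P:anti}
\begin{enumerate}
\item If $\pi:Y\to X$ is a birational morphism to a normal projective surface and $\pi(D)$ is finite, then $X$ has property \textup{(F)}.
\item If $\Lambda_D$ has finite image in $\Pic(D)$, then $Y$ has property \textup{(F)}.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $Y\neq\PP^2$. In case (2), put $X=Y$. Let $L$ run over the pullbacks to $Y$ of the ample classes on $X$ of square at most $d$. By Proposition \ref{P:cells}(2) there are ample classes $H_L$ on $Y$ with $H_L^2$ and $H_L\cdot L$ bounded. By Lemma \ref{L:bounded}(3), the pairs $(Y,H_L)$ define points of a Hilbert scheme of finite type.

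Take a component of the closure of this set of points. Its geometric generic fiber is a smooth rational surface other than $\PP^2$, by semicontinuity and Castelnuovo's criterion. A blowdown structure on that fiber spreads out over a variety dominating the component. By Noetherian induction, each $L$ admits a blowdown structure on $Y$ for which $e$ and the $H_L$-degrees of the basis vectors are bounded. By \eqref{E:hodge}, the products $b\cdot L$ with the basis vectors $b$ are bounded. So the coordinates of $L$ in its basis take finitely many values.

We claim that the restrictions $b|_D$ also take finitely many values. In case (1), the projection of $b$ to the negative definite space $L^\perp$ has bounded square, and therefore so does its projection to the subspace $(\pi^*\Pic(X))^\perp$. Thus $b$ lies in finitely many cosets of $\pi^*\Pic(X)$, and this group restricts trivially to $D$. In case (2), the components of $D$ have bounded $H_L$-degree by Lemma \ref{L:bounded}(2), so their products with $b$ are bounded by \eqref{E:hodge}. Thus $b$ lies in finitely many cosets of $\Lambda_D$. This proves the claim.

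By Lemma \ref{L:torelli}, two classes $L$ with the same $e$, the same coordinates and the same restricted bases differ by an automorphism of $Y$. It descends to $X$ as in Corollary \ref{C:F}.
\end{proof}

\section{The main theorem}\label{S:main}

We call a Weil divisor on a normal projective surface pseudo-effective if its numerical pullback to a resolution is pseudo-effective.

\begin{thm}\label{T:main}
Let $X$ be a normal projective surface over an algebraically closed field $k$ of characteristic $p>0$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $K_X$ is Cartier and numerically trivial.
\item[(b)] $k=\overline{\F}_p$ and $-K_X$ is pseudo-effective.
\item[(c)] $X$ is smooth and rational, and there is a $D\in|-K_X|$ such that $\Lambda_D$ has finite image in $\Pic(D)$.
\end{enumerate}
Let $\Gamma$ be the group of isometries of $N^1(X)$ that preserve the nef cone. Then $X$ has property \textup{(F)}, and the following statements hold.
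\begin{enumerate}
\item The image of $\Aut(X)\to\Gamma$ has finite index, and the kernel has finitely many connected components.
\item The group $\Aut(X)/\Aut^0(X)$ is finitely presented.
\item There is a rational polyhedral fundamental domain for $\Aut(X)$ on $\Nef(X)_+$.
\item The faces of $\Nef(X)_+$ form finitely many $\Aut(X)$-orbits. If $X$ is smooth, so do the integral curves of negative self-intersection.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\pi:Y\to X$ be the minimal resolution. Then $K_Y=\pi^*K_X-E$ with $E$ effective and exceptional, so $-K_Y$ is pseudo-effective in all three cases. We first prove property (F). Case (b) follows from Corollary \ref{C:F}, and case (c) is Proposition \ref{P:anti}(2).

In case (a), the divisor $E$ is integral. If $E=0$, then $K_Y$ is numerically trivial and hence torsion \cite{BM}, and Corollary \ref{C:F} applies. If $E\neq0$, then $Y$ is birationally ruled. When $Y$ is rational we have $E\in|-K_Y|$, and Proposition \ref{P:anti}(1) applies.

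Suppose then that $E\neq0$ and that $Y$ is ruled over a curve of positive genus. We claim that $\Nef(Y)$ is rational polyhedral. A negative curve that is not a component of $E$ is rational by adjunction, so it lies in a fiber. There are therefore finitely many negative curves. If $Y$ has Picard number $2$, its cone of curves is spanned by $E$ and a fiber.

If the Picard number is larger, let $Q$ be the polyhedral cone of classes that are nonnegative on all negative curves. Then $\Nef(Y)=Q\cap\overline{\ms C}$, where $\ms C$ is the positive cone of $Y$. If $Q\not\subset\overline{\ms C}$, the interior of $Q$ contains uncountably many isotropic rays of $\overline{\ms C}$. These rays are positive on every negative curve. So they are extremal in the closed cone of curves, and they are negative on $K_Y\equiv-E$. This contradicts the cone theorem. Hence $\Nef(Y)=Q$, proving the claim.

Now write an ample class $H\in N^1(Y)$ as $\sum a_ix_i$, where $a_i\geq0$ and the $x_i$ are fixed integral generators of $\Nef(Y)$. Then $H^2=\sum a_i\,H\cdot x_i\geq\sum a_i$. So $Y$ has only finitely many ample classes of bounded square, and Corollary \ref{C:F}(2) completes the proof of (F).

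Statement (3) now follows from Corollary \ref{C:F}(1). For (1), fix an ample class $H$. Its stabilizer in $\Gamma$ is finite, and by (F) its $\Gamma$-orbit is a finite union of $\Aut(X)$-orbits. So the image has finite index. The automorphisms fixing $H$ form a group scheme of finite type, which gives the assertion about the kernel. The image is finitely presented by Looijenga's theorem, and (2) follows.

For (4), take a point in the relative interior of a face of $\Nef(X)_+$. It lies in the relative interior of a face $P$ of some translate of the fundamental domain, and the given face is the smallest one containing $P$. There are finitely many orbits of such $P$. If $X$ is smooth and $B$ is a negative curve, the nef classes $H-(H\cdot B/B^2)B$, with $H$ ample, span $B^\perp$. So $B$ is determined by the face $\Nef(X)_+\cap B^\perp$.
\end{proof}

For a smooth K3 surface the group $\Aut^0(X)$ is trivial, so case (a) contains \cite[Theorem 6.1]{LM}. The proof uses neither lifting nor the Tate conjecture, and it makes no exception for $p=2$.

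\begin{remark}
Let $k=\overline{\F}_p$, and let $\Delta$ be any effective $\R$-divisor with $K_X+\Delta\equiv0$. Then (3) also holds for $\Aut(X,\Delta)$, as in the formulation of the conjecture in \cite{totaro}. Indeed, the crepant pullback $\Delta_Y$ to the minimal resolution is effective, and $\Delta_Y\cdot H\leq3H^2$ for ample $H$ by Lemma \ref{L:bounded}. Its components therefore have bounded degree, and we can record their images along with that of $Y$ in the first paragraph of the proof of Proposition \ref{P:finite}. The proof of Corollary \ref{C:F} then applies to $\Aut(Y,\Delta_Y)$ and $\Aut(X,\Delta)$.
\end{remark}

\begin{remark}
No other algebraically closed field can be allowed in (b), as a variant of Nagata's example shows. If $k$ is not algebraic over a finite field, then $k^\times$ has infinite rank. We can therefore blow up nine smooth points of an irreducible nodal cubic in such a way that $\Pic(X)\to\Pic(D)$ is injective, where $D$ is the strict transform. Then $D$ is nef and is the only anticanonical curve. Automorphisms act on $\Pic^0(D)$, and hence on $K_X^\perp$, by $\pm1$. As they fix $K_X$, they act trivially on $K_X^\perp$ and hence on $\Pic(X)$. There are no $(-2)$-curves, so each of the infinitely many classes $B$ with $B^2=K_X\cdot B=-1$ is a $(-1)$-curve. Thus (3) and (4) fail. The same surface shows that ``semiample'' cannot be weakened to ``nef'' in Theorem \ref{T:finite}.
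\end{remark}

We have not proved the full cone conjecture in dimension greater than $2$. By Corollary \ref{C:criterion}, what is missing for the cone property is a sufficient supply of polarizations of bounded degree. Removing global generation from Theorem \ref{T:finite} is equivalent to proving the conclusion of Lemma \ref{L:bounded}(3) for $X$. That is a case of Matsusaka's big theorem in positive characteristic, which we do not know how to prove in general.

\end{document}
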